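# Robustly learning a Gaussian: optimal error in polynomial time, and the cost of deletions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study learning a Gaussian with unknown mean and covariance after an adversary inserts an $\varepsilon$ fraction of points and deletes an $\eta\le\varepsilon$ fraction. For every $k\ge1$, we give an algorithm with running time polynomial in $\binom{d+2k}{2k}/\varepsilon$ and total variation error
$$O\big(\varepsilon+\sqrt{\varepsilon\eta}\,\log(1/\varepsilon)/k^2\big).$$
Without deletions, and in particular in Huber's model, this gives the optimal error $O(\varepsilon)$ in polynomial time from the optimal number $O(d^2/\varepsilon^2)$ of samples. This resolves an open problem of Diakonikolas, Kamath, Kane, Li, Moitra and Stewart. Under strong contamination it gives error $O(\varepsilon)$ in time $d^{O(\sqrt{\log(1/\varepsilon)})}\mathrm{poly}(1/\varepsilon)$. We prove a statistical query lower bound matching the whole trade-off.

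## 1. Introduction

Let $G=N(\mu,\Sigma)$ be an unknown nondegenerate Gaussian on $\mathbb R^d$, and let $0\le\eta\le\varepsilon$. An **$(\varepsilon,\eta)$-corrupted sample** is produced as follows. First, $n$ independent points are drawn from $G$. An adversary inspects them, deletes at most $\eta n$, and inserts at most $\varepsilon n$ arbitrary points.

The case $\eta=\varepsilon$ is *strong contamination*. After doubling $\varepsilon$, it contains the model of [1] with high probability. The case $\eta=0$ is *additive contamination*, which similarly contains Huber's model. Throughout, $L=\ln(1/\varepsilon)$, and $\tau$ is the failure probability.

### 1.1 Previous results

**Strong contamination.** The main theorem of Diakonikolas, Kamath, Kane, Li, Moitra and Stewart [1, Theorem 1.2] gives error $O(\varepsilon L^{3/2})$ in polynomial time from $\widetilde O(d^2\log^5(1/\tau)/\varepsilon^2)$ samples. The error was later improved to $O(\varepsilon L)$; see [2, Section 1.1].

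For *known* covariance, Diakonikolas, Kane and Stewart [3] obtained error $O(\varepsilon)$ in time $O_\varepsilon(d^{O(\sqrt L)})$. For unknown covariance, they proved that statistical query (SQ) algorithms with error $\varepsilon L^{1-c}$ have complexity $d^{\Omega(L^{c/4})}$.

**Additive contamination.** The authors of [1] obtained error $O(\varepsilon)$ in time $\mathrm{poly}(d)\,(1/\varepsilon)^{O(L^4)}$ from $\mathrm{poly}(d/\varepsilon)$ samples [2]. They posed polynomial running time as an open problem.

For known covariance, polynomial time is achieved in [2], and near-optimal sample size and time are achieved in Huber's model in [4]. For unknown covariance, even estimating the mean to error $O(\varepsilon\|\Sigma\|^{1/2})$ in polynomial time is recorded as open in [5, Section 1.3].

### 1.2 New results

For $G_0=N(\mu_0,\Sigma_0)$, define the affine-invariant parameter error
$$\operatorname{dist}(G_0,G)^2=\|\Sigma_0^{-1/2}(\mu-\mu_0)\|^2+\tfrac12\|\Sigma_0^{-1/2}\Sigma\Sigma_0^{-1/2}-I\|_F^2 .$$
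Running times are in the usual real-arithmetic model, with eigendecompositions and Gaussian sampling available.

**Theorem 1.** There are absolute constants $C,\varepsilon_0>0$ and a randomized algorithm with the following property. Let $0<\varepsilon\le\varepsilon_0$, $0\le\eta\le\varepsilon$ and $0<\tau\le1/2$. Let $k\ge1$ be an integer, and suppose
$$n\ge C\,\frac{D+\log(1/\tau)}{\varepsilon^2},\qquad D=\binom{d+2k}{2k}.$$
Given $\varepsilon,\tau,k$ and an $(\varepsilon,\eta)$-corrupted sample, the algorithm runs in time $n^{O(1)}$. With probability at least $1-\tau$, it outputs a Gaussian $\widehat G$ with
$$d_{TV}(\widehat G,G)+\operatorname{dist}(\widehat G,G)\le C\left(\varepsilon+\frac{\sqrt{\varepsilon\eta}\,L}{k^2}\right).$$

The algorithm does not need to know $\eta$. The theorem has three main consequences.

1. **Additive contamination.** With $k=1$, we get error $O(\varepsilon)$ in polynomial time from $O((d^2+\log(1/\tau))/\varepsilon^2)$ samples. This answers the questions in [2, 5]. The error is optimal, and this many samples are needed even without corruption (see [6] for the $d^2$ term). The guarantee survives the deletion of an $\varepsilon/L^2$ fraction of points.

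2. **Strong contamination, sample size.** With $k=1$, we get error $O(\varepsilon L)$ in polynomial time from the same number of samples. This removes all extra logarithmic factors from the sample bound of [1].

3. **Strong contamination, error.** We get error $O(\varepsilon+\varepsilon L/k^2)$ in time $d^{O(k)}\mathrm{poly}(1/\varepsilon,\log(1/\tau))$. So for every fixed $c>0$, error $c\,\varepsilon L+O(\varepsilon)$ is achievable in polynomial time. Taking $k=\lceil\sqrt L\rceil$ gives the optimal error $O(\varepsilon)$ for an arbitrary Gaussian. This takes polynomial time whenever $d\le e^{O(\sqrt L)}$.

Under strong contamination in unrestricted dimension, our polynomial-time error is still of order $\varepsilon L$. For SQ algorithms this is unavoidable, as is the entire trade-off.

Call a distribution $A$ an $(\varepsilon,\eta)$-corruption of $G$ if it is proportional to $G-S+Q$, where $0\le S\le G$ has mass at most $\eta$ and $Q\ge0$ has mass at most $\varepsilon$. A statistical query of tolerance $\zeta$ is a function $f:\mathbb R^d\to[-1,1]$. It is answered by any number within $\zeta$ of $\mathbb E_Af$.

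**Theorem 2.** There are absolute constants $c,\varepsilon_0>0$ with the following property. Fix $0<\varepsilon\le\varepsilon_0$, $0\le\eta\le\varepsilon$ and an integer $k\ge1$, and let $d$ be sufficiently large in terms of these. No algorithm making at most $2^{d^{1/4}}$ queries of tolerance $d^{-k/4}$ can learn every Gaussian from every $(\varepsilon,\eta)$-corruption, with probability $2/3$, to total variation error
$$c\left(\varepsilon+\sqrt{\varepsilon\eta}\,L/k^2\right).$$

For large $d$, this improves the exponent $L^{c/4}$ of [3] to $L^{c/2}$, which Theorem 1 matches.

### 1.3 Ideas and credit

The filter in [2] can afford to discard only an $O(\varepsilon/L)$ fraction of the inliers. Our filter may discard a small *constant* fraction. It produces an explicit weight function on $\mathbb R^d$, which we apply to both the data and the model, so the bias cancels. The weights have the form $(1+s)^{-2}$, where $s$ is a sum of squares. Such functions are averages of indicators from a class of VC dimension $O(D)$, which gives the sample bound.

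To control deletions, we approximate any normalized quadratic by a polynomial of degree $2k$ that is bounded by $O(L/k^2)$ outside a negligible set. It is an entry of a Chebyshev polynomial applied to a matrix.

Several ingredients come from earlier work.

- The filter in Section 4 is that of [1], and its analysis uses a minimax argument in the style of [7].
- Filtering squared polynomials against a known reference distribution appears in [8, 9].
- The matrix in Section 6 was suggested by the encoding of a mean as an eigenvalue in quantum mean estimation [10].
- The lower bound uses the hidden-direction method of [3]. Duality is a standard way to match moments; see [11].

## 2. Preliminaries

The letter $C$ denotes absolute constants that may change from line to line. We assume that $\varepsilon$ is below a sufficiently small absolute constant.

In proving Theorem 1, we assume that **$k$ is odd and $k\le\sqrt L$**. Replacing $k$ by the largest odd integer not exceeding $\min(k,\sqrt L)$ changes the claimed error by at most a constant factor.

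For a signed measure $\nu$, write $\nu[f]=\int f\,d\nu$. Let $\gamma=N(0,I)$, and let $\|f\|_r$ be the $L^r(\gamma)$ norm. Let $\mathcal P_j$ be the space of polynomials of degree at most $j$, so that $\dim\mathcal P_{2k}=D$. Gaussian hypercontractivity [12, Chapter 5] states that
$$\|p\|_r\le(r-1)^{j/2}\|p\|_2\qquad(p\in\mathcal P_j,\ r\ge2).\tag{1}$$

Let $\mathcal H$ be the space of quadratics of $\gamma$-mean zero. Its elements have the form
$$h(x)=m\cdot x+\tfrac12(x^TBx-\operatorname{tr}B),\qquad \|h\|_2^2=\|m\|^2+\tfrac12\|B\|_F^2,$$
with $B$ symmetric. When $I+B\succ0$, put $G_h=N(m,I+B)$. Then $\operatorname{dist}(\gamma,G_h)=\|h\|_2$.

After a rotation, $h=\sum_i(\lambda_i(x_i^2-1)+m_ix_i)$ and $\|h\|_2^2=\sum_i(2\lambda_i^2+m_i^2)$. We have
$$\gamma[e^{zh}]\le e^{z^2\|h\|_2^2}\qquad\text{if }|z|\max_i|\lambda_i|\le\tfrac14.\tag{2}$$
Indeed, put $a=2z\lambda_i\in[-\frac12,\frac12]$. Coordinate $i$ contributes
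$$-\tfrac12\big(\ln(1-a)+a\big)+\frac{z^2m_i^2}{2(1-a)}\le 2z^2\lambda_i^2+z^2m_i^2$$
to the logarithm of the left side.

**Lemma 3 (linearization).** If $h\in\mathcal H$ and $\|h\|_2$ is below a small absolute constant, then
$$\|dG_h/d\gamma-1-h\|_2\le C\|h\|_2^2 .$$
Consequently, $d_{TV}(G_0,G)\le C\operatorname{dist}(G_0,G)$ for all nondegenerate Gaussians.

*Proof.* Let $\delta=\|h\|_2$ and $g=\ln(dG_h/d\gamma)$. The quadratic part of $g$ is $\frac12x^T(I-(I+B)^{-1})x$, and
$$\|I-(I+B)^{-1}-B\|_F\le C\delta^2.$$
Its linear coefficient is $(I+B)^{-1}m=m+O(\delta^2)$. If $b_i$ are the eigenvalues of $B$, its mean is
$$\gamma[g]=\tfrac12\sum_i\Big(\frac{b_i}{1+b_i}-\ln(1+b_i)\Big)-\tfrac12m^T(I+B)^{-1}m=O(\delta^2).$$
Thus $\|g-h\|_2\le C\delta^2$. By (1) and (2),
$$\|e^g-1-g\|_2\le\|g^2e^{|g|}\|_2\le\|g\|_8^2\,\|e^{|g|}\|_4\le C\delta^2.$$
The last assertion follows from affine invariance and $d_{TV}\le1$. ∎

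Let $G_n$ be the empirical distribution of the clean sample, and let $P$ be the uniform distribution on the observed points. Let $S$ put mass $1/n$ on each deleted point. The only property of the corruption that we use is
$$P\ge(1-\varepsilon)(G_n-S),\qquad 0\le S\le G_n,\qquad S[1]\le\eta.\tag{3}$$
In particular, $d_{TV}(P,G_n)\le2\varepsilon$.

## 3. One condition on the clean sample

Let $\mathcal A$ consist of the intersections of at most nine sets $\{p>0\}$ with $p\in\mathcal P_{2k}$. The sets $\{p>0\}$ have VC dimension at most $D$. By the Sauer–Shelah lemma, $\mathcal A$ has VC dimension $O(D)$.

**Lemma 4.** With probability at least $1-\tau/2$,
$$|G_n(A)-G(A)|\le\varepsilon\,(G(A)+\varepsilon)^{1/3}\le2\varepsilon\qquad\text{for all }A\in\mathcal A.\tag{4}$$

*Proof.* We use the following theorem of Li, Long and Srinivasan [13]. Consider a class of VC dimension $V$ and numbers $\lambda,r,\tau'\in(0,\frac12]$. If
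$$n\ge \frac{C}{\lambda^2r}\big(V\log(1/r)+\log(1/\tau')\big),$$
then with probability at least $1-\tau'$, every set in the class satisfies
$$|G_n(A)-G(A)|\le\lambda\,(G_n(A)+G(A)+r).$$

For $1\le j\le\lceil\log_2(1/\varepsilon)\rceil$, apply this with $r_j=2^{-j}$, $\lambda_j=\varepsilon r_j^{-2/3}/18\le\frac12$ and $\tau_j=\tau2^{-j-1}$. The required sample size is at most $C\varepsilon^{-2}2^{-j/3}(Dj+\log(1/\tau))$, which our hypothesis provides for every $j$.

Given $A$, choose $j$ with $r_j\le G(A)+\varepsilon\le4r_j$. The deviation $\Delta=|G_n(A)-G(A)|$ satisfies $\Delta\le\lambda_j(\Delta+9r_j)$. Hence $\Delta\le18\lambda_jr_j=\varepsilon r_j^{1/3}$. ∎

We assume (4) through Section 7. It is affine invariant, so it survives data-dependent affine changes of coordinates.

**Lemma 5.** Let $s$ be any sum of squares of elements of $\mathcal P_{2k}$. Then
$$\big|(G_n-G)[(1+s)^{-j}]\big|\le2\varepsilon\qquad(j=1,2).\tag{5}$$
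Moreover, for every $p\in\mathcal P_{2k}$ and $Y>0$,
$$\big|(G_n-G)[(1+s)^{-2}\min(p^2,Y)]\big|\le2\varepsilon\int_0^Y\big(G(p^2>y)+\varepsilon\big)^{1/3}dy.\tag{6}$$

*Proof.* Write $s=\sum_ip_i^2$, and put $p_g=\sum_ig_ip_i$ with independent standard normal $g_i$. Let $\xi>0$ be independent of these, with $\Pr(\xi>y)=e^{-y^2/2}$. For fixed $x$ we have $p_g(x)\sim N(0,s(x))$, so
$$\Pr\big(|p_g(x)|<\xi\big)=\mathbb E\,e^{-p_g(x)^2/2}=(1+s(x))^{-1/2}.$$
Intersecting $2j$ independent copies of the set $\{|p_g|<\xi\}$ gives $(1+s)^{-j}=\mathbb E\,1_A$. Here $A$ is a random intersection of $4j\le8$ polynomial threshold sets. Averaging (4) proves (5).

For (6), also write
$$\min(p^2,Y)=\int_0^Y\big(1_{p>\sqrt y}+1_{-p>\sqrt y}\big)\,dy,$$
and apply (4) to the sets $A\cap\{\pm p>\sqrt y\}$. ∎

## 4. A coarse estimate

This section uses the standard filter. We give the proof to show that condition (4) suffices.

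**Lemma 6.** From $P$, one can compute in polynomial time a Gaussian $G_0$ with $\operatorname{dist}(G_0,G)\le C_1\sqrt\varepsilon$, where $C_1$ is an absolute constant.

*Proof.* **A well-behaved part of the sample.** Let $s$ be a sum of squares of quadratics with $G[s]=1$. Applying (5) to $\varepsilon s$ gives
$$\frac\varepsilon2\,G_n[\min(s,1/\varepsilon)]\le G_n\Big[\frac{\varepsilon s}{1+\varepsilon s}\Big]\le3\varepsilon .$$
So the restriction $T_s$ of $G_n$ to $\{s\le1/\varepsilon\}$ has mass at least $1-6\varepsilon$ and satisfies $T_s[s]\le6$.

The set of such $s$ is compact and convex. So is the set of measures $0\le T\le G_n$ of mass at least $1-6\varepsilon$. By the minimax theorem, a single such $T$ satisfies
$$T[p^2]\le6\,G[p^2]\qquad\text{for all }p\in\mathcal P_2.\tag{7}$$

We claim that every $0\le T'\le T$ of mass at least $1-16\varepsilon$ satisfies
$$\big|T'[p-G[p]]\big|\le27\sqrt{\varepsilon\operatorname{Var}_Gp}\qquad\text{for all }p\in\mathcal P_2.\tag{8}$$
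Normalize so that $G[p]=0$ and $G[p^2]=1$. Write $p=f+r$, where $f$ is $p$ clipped to $[-\varepsilon^{-1/2},\varepsilon^{-1/2}]$. Then $|r|\le\sqrt\varepsilon\,p^2$, and
$$T'[p]=T'[r]+(T'-G_n)[f]+(G_n-G)[f]-G[r].$$
The four terms have absolute values at most $6\sqrt\varepsilon$, $16\sqrt\varepsilon$, $4\sqrt\varepsilon$ and $\sqrt\varepsilon$. For the third, integrate (4) over the level sets of $f$. This proves (8).

**The algorithm.** Start with weights $a\equiv1$ on the observed points, and repeat the following.

1. Let $W=aP$. Let $G_0$ be the Gaussian with the mean and covariance of $W/W[1]$.
2. By an eigenvector computation, maximize $\lambda=W[p^2]$ over $p\in\mathcal P_2$ with $G_0[p]=0$ and $G_0[p^2]=1$.
3. If $\lambda\le300$, output $G_0$. Otherwise multiply $a$ by $1-p^2/\max_{\operatorname{supp}W}p^2$.

Each update sets another weight to zero, so there are $O(n)$ rounds.

**Analysis.** Put $T_0=(1-\varepsilon)\min(T,G_n-S)$. By (3), $P=T_0+Q_0$ with $Q_0\ge0$ and $Q_0[1]\le8\varepsilon$. We maintain the invariant $T_0[1-a]\le Q_0[1-a]$.

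Write $W=T'+Q'$, where $T'=aT_0$ and $Q'=aQ_0$. The invariant gives $T'[1]\ge1-16\varepsilon$, so (8) applies.

For affine $\ell$, we have $\operatorname{Var}_G(\ell^2)\le2G[\ell^2]^2$. Therefore (8) gives
$$G_0[\ell^2]\ge W[\ell^2]\ge T'[\ell^2]\ge\tfrac12G[\ell^2].$$
Thus $G_0$ is nondegenerate. In coordinates where $G_0=\gamma$, we have $\Sigma+\mu\mu^T\preceq2I$. For $p=x^TAx+b\cdot x+c$ with $A$ symmetric, it follows that
$$\operatorname{Var}_Gp=2\|\Sigma^{1/2}A\Sigma^{1/2}\|_F^2+\|\Sigma^{1/2}(2A\mu+b)\|^2\le40\|A\|_F^2+4\|b\|^2\le20\operatorname{Var}_\gamma p .$$

Every $p$ that is feasible in step 2 satisfies
$$0=W[p]=T'[1]\,G[p]+T'[p-G[p]]+Q'[p].$$
Cauchy–Schwarz gives $|Q'[p]|\le\sqrt{8\varepsilon\lambda}$. Together with (8), this yields
$$|G[p]|\le C\sqrt{\varepsilon(1+\lambda)}.\tag{9}$$

If $\lambda>300$, then by (7) and (9) the maximizer satisfies
$$T'[p^2]\le120+C\varepsilon(1+\lambda)\le\lambda/2.$$
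Hence $T'[p^2]\le Q'[p^2]$, and the update preserves the invariant.

If $\lambda\le300$, taking the supremum over $p$ in (9) gives
$$\|\mu\|^2+\tfrac12\|\Sigma+\mu\mu^T-I\|_F^2\le C\varepsilon.$$
This implies the lemma. ∎

## 5. Filtering the data and the model together

Change coordinates so that the output of Lemma 6 is $\gamma$. Then $G=G_{h_*}$ for some $h_*$ in the ball
$$\mathcal B=\{h\in\mathcal H:\|h\|_2\le C_1\sqrt\varepsilon\}.$$
Define the signed measures $\nu_h=(1+h)\gamma$, and put $\nu_*=\nu_{h_*}$. Lemma 3 gives, for every $f\in L^2(\gamma)$,
$$|(G-\nu_*)[f]|\le C\varepsilon\|f\|_2,\qquad |G[f]|\le2\|f\|_2.\tag{10}$$
By (3), (5) and (10), there is an absolute constant $C_2$ such that $\alpha=C_2\varepsilon$ satisfies
$$\big|(P-\nu_*)[(1+s)^{-j}]\big|\le\alpha\qquad(j=1,2)\tag{11}$$
for every sum of squares $s$ of elements of $\mathcal P_{2k}$.

Let $\Phi=(\Phi_1,\dots,\Phi_D)$ be the orthonormal Hermite basis of $\mathcal P_{2k}$. Define
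$$\mathcal S=\{\Phi^TM\Phi:M\succeq0,\ \operatorname{tr}M=1\},\qquad K=20000,\qquad\theta=\frac{\alpha}{6KD^2}.$$
Every $\sigma\in\mathcal S$ is a sum of squares with $\gamma[\sigma]=1$ and $\sigma(x)\le\|\Phi(x)\|^2$.

**Algorithm.** Start with $s(x)=\|\Phi(x)\|^2/(KD)$, and repeat the following.

1. Put $w=(1+s)^{-2}$. Consider the game with bi-affine payoff
$$\Gamma(h;\sigma,z)=(P-\nu_h)[w(\sigma-z)],\qquad h\in\mathcal B,\quad(\sigma,z)\in\mathcal S\times[0,2].$$
2. Compute an approximate value $V$ and strategies $\hat h$ and $(\hat\sigma,\hat z)$ such that
$$\max_{\sigma,z}\Gamma(\hat h;\sigma,z)\le V+\alpha,\qquad\min_h\Gamma(h;\hat\sigma,\hat z)\ge V-\alpha.$$
3. If $V\le(K+3)\alpha$, output $\widehat G=G_{\hat h}$, mapped back to the original coordinates. Otherwise replace $s$ by $s+\theta\hat\sigma$.

**Lemma 7.** The algorithm makes at most $24D^2/\alpha$ updates. At termination,
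$$\gamma[1-w]\le1/2000,\tag{12}$$
$$(P-\nu_{\hat h})[wp^2]\le C\varepsilon\|p\|_2^2\qquad\text{for all }p\in\mathcal P_{2k},\tag{13}$$
$$|(\nu_*-\nu_{\hat h})[w]|\le C\varepsilon.\tag{14}$$

*Proof.* Let $F(y)=y/(1+y)$, and consider the potential $\Psi(s)=(P-\nu_*)[F(s)]$. Since $(P-\nu_*)[1]=0$, inequality (11) gives $|\Psi(s)|\le\alpha$ at all times.

When an update occurs, (11) also gives
$$(P-\nu_*)[w\hat\sigma]=\Gamma(h_*;\hat\sigma,\hat z)+\hat z\,(P-\nu_*)[w]\ge K\alpha.$$
The initialization ensures that $\hat\sigma\le\|\Phi\|^2\le KDs$ pointwise. Since $F'(s)=w$, Taylor's theorem gives
$$|F(s+\theta\hat\sigma)-F(s)-\theta w\hat\sigma|\le\frac{\theta^2\hat\sigma^2}{(1+s)^3}\le\theta^2K^2D^2.$$
The measure $|P-\nu_*|$ has mass at most $3$. So each update increases $\Psi$ by at least
$$\theta K\alpha-3\theta^2K^2D^2=\theta K\alpha/2.$$
The number $N$ of updates therefore satisfies $N\theta\le4/K$, which is the claimed bound.

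It follows that $\gamma[s]\le5/K$. Since $1-w\le2s$, we get (12).

At termination, $\Gamma(\hat h;\sigma,z)\le(K+4)\alpha$ for all $\sigma,z$. Taking $\sigma=p^2/\|p\|_2^2$ and $z=0$ gives (13). Taking $\sigma=1$ and $z\in\{0,2\}$ gives $|(P-\nu_{\hat h})[w]|\le(K+4)\alpha$. Together with (11), this proves (14). ∎

**Implementing step 2.** In Hermite coordinates, the coefficients of $\Gamma$ are given by the numbers $P[w\Phi_i\Phi_j]$ and $\gamma[w\Phi_i\Phi_j\Phi_l]$. We have $|w\Phi_i\Phi_j|\le KD$ pointwise, wherever the outliers lie.

Numbers of the first kind are finite sums. Those of the second kind are means of random variables with second moment at most $K^2D^2$. We estimate them by the median of means, using fresh points that the algorithm draws from $\gamma$. This approximates $\Gamma$ uniformly within $\alpha/2$ in time $\mathrm{poly}(D/\varepsilon)\log(1/\tau)$, with failure probability at most $\tau/2$ over all rounds.

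The estimated game has coefficients of size $O(D)$. Its strategy sets have bounded diameter, and Euclidean projection onto them takes polynomial time. Running online projected gradient descent for both players and averaging the iterates solves it within $\alpha/2$ in $\mathrm{poly}(D/\varepsilon)$ steps [14]. The total running time is therefore $n^{O(1)}$.

## 6. A bounded approximation to any quadratic

The next lemma is used only in the analysis. For $k=1$ it holds with $U=u$ by (2), so the first two consequences of Theorem 1 do not need its proof.

**Lemma 8.** Let $k\le\sqrt L$ be odd, and let $u\in\mathcal H$ have $\|u\|_2=1$. There is $U\in\mathcal P_{2k}$ such that
$$\|U-u\|_{16}\le\tfrac14,\qquad\gamma(|U|>\kappa)\le\varepsilon^4,$$
where $\kappa=C_3L/k^2$ and $C_3$ is an absolute constant.

*Proof.* Rotate so that $u=\sum_i\lambda_i(x_i^2-1)+m\cdot x$. Then $\sum_i\lambda_i^2\le\frac12$. Let $J\ge1$ be an absolute constant chosen below, and put
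$$R=100\sqrt L,\qquad b=R/k\ge1,\qquad\beta=Jb,\qquad\mathcal I=\{i:|\lambda_i|\ge4J/k\}.$$
Let $\Lambda=\operatorname{diag}(\lambda_i)_{i\in\mathcal I}$. Then
$$|\mathcal I|\le k^2\le L,\qquad|\operatorname{tr}\Lambda|\le k,\qquad\|\beta\Lambda^{-1}\|\le R/4.$$

**The construction.** Define the symmetric matrix
$$H(x)=\begin{pmatrix}a(x)&x_{\mathcal I}^T\\ x_{\mathcal I}&-\beta\Lambda^{-1}\end{pmatrix},\qquad a(x)=\frac{u(x)-x_{\mathcal I}^T\Lambda x_{\mathcal I}}{\beta}.$$
If $\mathcal I$ is empty, this is a $1\times1$ matrix. Let $e$ be the first coordinate vector.

Since $k$ is odd, $q(y)=b\sin(k\arcsin(y/R))$ is an odd polynomial of degree $k$, namely a rescaled Chebyshev polynomial. Set
$$U(x)=\beta\,e^Tq(H(x))\,e.$$
The entries of $H$ have degree at most $2$, so $U\in\mathcal P_{2k}$.

Let $g$ be the polynomial $q(y)/y$. For $y=R\sin\phi$ with $|\phi|\le\pi/2$,
$$g(y)=\frac{\sin k\phi}{k\sin\phi}=\frac1k\sum_{|j|\le(k-1)/2}\cos(2j\phi).$$
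Hence, on $[-R,R]$,
$$|q|\le b,\qquad|g|\le1,\qquad|g(y)-1|\le k|\phi|\le2|y|/b.\tag{15}$$

**The matrix is usually bounded.** Put $u'=u-\sum_{i\in\mathcal I}\lambda_i(x_i^2-1)$, and define
$$E=\{\|x_{\mathcal I}\|\le R/4,\ |u'|\le\beta R/4\}.$$
On $E$ we have $|a|=|u'-\operatorname{tr}\Lambda|/\beta\le R/2$. Thus $\|H\|\le R$, and so
$$|U|\le\beta b=10^4JL/k^2=:\kappa.$$

Gaussian concentration and $|\mathcal I|\le L$ give $\gamma(\|x_{\mathcal I}\|>25\sqrt L)\le e^{-288L}$. The quadratic coefficients of $u'$ have magnitude below $4J/k$, so (2) applies with $z=\pm k/(16J)$. It gives
$$\gamma(|u'|>\beta R/4)\le2\exp(z^2-R^2/64)\le2e^{-156L}.$$
Therefore $\gamma(E^c)\le\varepsilon^{150}$, which proves the tail bound.

**Approximation on $E$.** Put $\omega=(0,\Lambda x_{\mathcal I}/\beta)$. Direct multiplication gives
$$H(e+\omega)=(u/\beta)\,e.$$
Hence $q(H)(e+\omega)=(u/\beta)\,g(H)e$. Multiply on the left by $\beta(e-\omega)^T$. The cross terms cancel by symmetry, leaving
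$$U=u\,(e-\omega)^Tg(H)e+\beta\,\omega^Tq(H)\,\omega.\tag{16}$$

On $E$, the spectral theorem and (15) give
$$\|(g(H)-I)e\|\le\frac2b\|H(e+\omega)\|+2\|\omega\|=\frac{2|u|}{\beta b}+2\|\omega\|.$$
Let $Z=\|\Lambda x_{\mathcal I}\|=\beta\|\omega\|$. Substituting into (16), we find on $E$ that
$$|U-u|\le|u|\Big(\frac{2|u|}{\beta b}+3\|\omega\|\Big)+\beta b\|\omega\|^2\le\frac{2u^2+3|u|Z+Z^2}{J}.$$
By (1), $\|u\|_{32}\le31$. Also $\|Z^2\|_{16}\le\sum_i\lambda_i^2\|x_i^2\|_{16}\le C$. We can therefore fix $J$ so that $\|(U-u)1_E\|_{16}\le\frac18$.

**Approximation off $E$.** By Hölder's inequality and (1),
$$\|(U-u)1_{E^c}\|_{16}\le\gamma(E^c)^{1/32}\|U-u\|_{32}\le\varepsilon^{150/32}\,31^k\,\|U-u\|_2\le\tfrac12\|U-u\|_{16}.$$
Adding the two bounds and rearranging gives $\|U-u\|_{16}\le\frac14$. ∎

## 7. Proof of Theorem 1

Let $w$ and $\hat h$ be as in Lemma 7. Write $h_*-\hat h=\rho u$ with $\rho\ge0$, $u\in\mathcal H$ and $\|u\|_2=1$. Take $U$ and $\kappa$ from Lemma 8, and define
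$$t=\min\Big(\frac1{22},\ \frac{\sqrt{\varepsilon/\eta}}{\kappa}\Big),\qquad p=1+tU,\qquad Y=(1+t\kappa)^2,\qquad f=\min(p^2,Y).$$
If $\eta=0$, take $t=1/22$. By (1) and these choices,
$$\|p\|_{16}\le2,\qquad Y\le CL^2,\qquad\eta Y\le2\eta+2\eta t^2\kappa^2\le4\varepsilon.$$

**The adversary cannot make $P[wp^2]$ too small.** By (10), $G[p^8]\le C$. Thus $G(p^2>y)\le\min(1,Cy^{-4})$, and (6) gives
$$|(G_n-G)[wf]|\le C\varepsilon\,(1+\varepsilon^{1/3}Y)\le C\varepsilon.$$
We have $f=p^2$ whenever $|U|\le\kappa$. By (10) and Hölder's inequality,
$$G[p^2-f]\le2\|p\|_8^2\,\gamma(|U|>\kappa)^{1/4}\le C\varepsilon.$$
Using (3), these two estimates, and (10), we obtain
$$P[wp^2]\ge(1-\varepsilon)\,G_n[wf]-\eta Y\ge G[wp^2]-C\varepsilon\ge\nu_*[wp^2]-C\varepsilon.$$
Comparison with (13) gives
$$\rho\,\gamma[uwp^2]=(\nu_*-\nu_{\hat h})[wp^2]\le C\varepsilon.\tag{17}$$

**Extracting the parameter error.** Expand
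$$\gamma[uwp^2]=\gamma[uw]+2t\,\gamma[uwU]+t^2\gamma[uwU^2].$$
For the first term, (14) says that $\rho\,|\gamma[uw]|\le C\varepsilon$.

For the second, (12) and $\|u\|_4\le3$ give
$$\gamma[uwU]\ge1-\gamma[(1-w)u^2]-\|U-u\|_2\ge1-\frac9{\sqrt{2000}}-\frac14\ge\frac12.$$
For the third,
$$|\gamma[uwU^2]|\le\|U\|_4^2\le(3+\tfrac14)^2\le11.$$

Since $t-11t^2\ge t/2$, inequality (17) implies $\rho t\le C\varepsilon$. Therefore
$$\rho\le C(\varepsilon+\kappa\sqrt{\varepsilon\eta})\le C\Big(\varepsilon+\frac{\sqrt{\varepsilon\eta}\,L}{k^2}\Big).$$

Because $\hat h\in\mathcal B$, the covariance of $G_{\hat h}$ is at least $I/2$. Hence $\operatorname{dist}(G_{\hat h},G_{h_*})\le2\rho$, and Lemma 3 gives the total variation bound. The only failure events are the failure of (4) and of the integral estimates. Each has probability at most $\tau/2$. ∎

## 8. Proof of Theorem 2

Two Gaussians $G,G'$ at total variation distance $\varepsilon$ have a common $(\varepsilon,0)$-corruption, proportional to $\max(G,G')$. So no algorithm achieves error $\varepsilon/3$ with probability $2/3$.

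This proves the theorem if $\eta=0$ or $k>\sqrt L$. In the remaining case, it suffices to rule out error $c\sqrt{\varepsilon\eta}\,L/k^2$. Write $\gamma_1=N(0,1)$.

**Lemma 9.** Let $\eta>0$ and $1\le k\le\sqrt L$. Put $\rho=c_0\sqrt{\varepsilon\eta}\,L/k^2$, where $c_0$ is a sufficiently small absolute constant. Then $G_1=N(0,1-\rho)$ has an $(\varepsilon,\eta)$-corruption $A$ whose first $2k$ moments equal those of $\gamma_1$, and for which $dA/d\gamma_1$ is bounded.

*Proof.* We may assume $\rho\le1/10$. Consider the measures $Q-S$ such that

- $Q\ge0$ has a bounded, compactly supported density;
- $0\le S\le G_1$ and $S[1]\le\eta/2$.

Their moment vectors of orders $0,\dots,2k$ form a convex set. We claim that this set contains the moment vector of $(1+\varepsilon/2)\gamma_1-G_1$. Given the claim, $Q[1]=\varepsilon/2+S[1]\le\varepsilon$, and we take
$$A=\frac{G_1-S+Q}{1+\varepsilon/2}.$$

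Suppose the claim fails. By finite-dimensional separation, there is a nonzero polynomial $F$ of degree at most $2k$ such that
$$(1+\varepsilon/2)\,\gamma_1[F]-G_1[F]\le Q[F]-S[F]$$
for all admissible $Q,S$. Since $Q$ can be scaled arbitrarily, $F\ge0$ on $\mathbb R$. Taking $Q=0$ gives, for every admissible $S$,
$$\frac\varepsilon2\gamma_1[F]+S[F]\le(G_1-\gamma_1)[F].\tag{18}$$
Put $R=\sqrt L$ and $M=(\max_{[-R,R]}F)^{1/2}>0$.

**The left side of (18).** Markov's polynomial inequality [15] gives $|F'|\le4k^2M^2/R$ on $[-R,R]$. So $F\ge M^2/2$ on a subinterval of length $R/(8k^2)\ge1/(8R)$.

The density of $G_1$ on $[-R,R]$ is at least $\varepsilon^{2/3}/3$. The subinterval therefore has $G_1$-mass at least $\varepsilon^{2/3}/(24R)\ge\eta$. Choose $S$ of mass $\eta/2$ supported there. The left side of (18) is then at least
$$\frac\varepsilon2\gamma_1[F]+\frac\eta4M^2\ge\sqrt{\varepsilon\eta/2}\;M\sqrt{\gamma_1[F]}.\tag{19}$$

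**The right side of (18).** Since $F\ge0$, we can write $F=|p|^2$ on $\mathbb R$, with $p$ a complex polynomial of degree at most $k$. Bernstein's growth inequality [15] gives
$$|p(Rz)|\le M\big(|z|+\sqrt{1+|z|^2}\big)^k\le Me^{k|z|}\qquad(z\in\mathbb C).$$
Cauchy's estimate on a circle of radius $R/k\ge1$ then gives
$$|p''(x)|\le2e\,(k/R)^2Me^{|x|}\qquad(x\in\mathbb R).$$

We have $F''=2|p'|^2+2\operatorname{Re}(\bar p\,p'')\ge-2|p||p''|$. Also $N(0,v)\le2\gamma_1$ as measures when $1-\rho\le v\le1$. By the heat equation and Cauchy–Schwarz,
$$(G_1-\gamma_1)[F]=-\frac12\int_{1-\rho}^1N(0,v)[F'']\,dv\le2\rho\,\gamma_1\big[|p||p''|\big]\le C\rho\,\frac{k^2}{L}\,M\sqrt{\gamma_1[F]}.$$
For small $c_0$, this contradicts (18) and (19). ∎

We finish with the hidden-direction argument of [3]. Let $\psi=dA/d\gamma_1-1$ and $\chi=\gamma_1[\psi^2]<\infty$. Note that $\chi$ does not depend on $d$.

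For a unit vector $v$, put $\psi_v(x)=\psi(v\cdot x)$. Then $A_v=(1+\psi_v)\gamma$ is an $(\varepsilon,\eta)$-corruption of $G^v=N(0,I-\rho vv^T)$. The normalized Hermite coefficients $a_j$ of $\psi$ vanish for $j\le2k$, so
$$|\gamma[\psi_v\psi_{v'}]|=\Big|\sum_{j>2k}a_j^2(v\cdot v')^j\Big|\le\chi\,|v\cdot v'|^{2k+1}.$$

Independent uniform unit vectors satisfy $\Pr(|v\cdot v'|>d^{-1/4})\le2e^{-\sqrt d/2}$. By a union bound, there is a set $\mathcal V$ of $\lfloor e^{\sqrt d/5}\rfloor$ unit vectors whose pairwise inner products have magnitude at most $d^{-1/4}$. Put $\zeta=d^{-k/4}$. For large $d$, distinct $v,v'\in\mathcal V$ satisfy
$$|\gamma[\psi_v\psi_{v'}]|\le\zeta^2/2,\qquad d_{TV}(G^v,G^{v'})\ge c_1\rho,$$
where $c_1>0$ is absolute. For the second inequality, project onto $v$: one variance is $1-\rho$, and the other lies in $[1-\rho/2,1]$.

Fix a query $f$, and suppose that $m$ vectors $v\in\mathcal V$ have $|A_v[f]-\gamma[f]|>\zeta$. Summing over these vectors with suitable signs and applying Cauchy–Schwarz gives
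$$m^2\zeta^2\le\Big\|\sum_v\pm\psi_v\Big\|_2^2\le m\chi+m^2\zeta^2/2.$$
Thus $m\le2\chi d^{k/2}$.

Let the oracle answer $\gamma[f]$ whenever this answer is valid. Fix the algorithm's random choices. For all but $2^{d^{1/4}}\cdot2\chi d^{k/2}$ vectors $v$, every answer is $\gamma[f]$, so the algorithm produces the same output. That output is within $c_1\rho/3$ of at most one $G^v$.

For uniformly random $v\in\mathcal V$, the probability of error at most $c_1\rho/3$ is therefore at most
$$\frac{2^{d^{1/4}}\cdot2\chi d^{k/2}+1}{|\mathcal V|},$$
which tends to zero as $d\to\infty$. This proves Theorem 2. ∎
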